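\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Embeddings in codimension three]{A homological approach to embeddings of polyhedra and compacta in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which compact metric spaces embed in a closed piecewise linear manifold $M$ of dimension $d$, and prove that for spaces of dimension at most $d-3$ the answer depends only on the homotopy type of $M$. This extends the Browder--Casson--Haefliger--Sullivan--Wall theorem from submanifolds to arbitrary compacta, with no metastable range hypothesis and no condition on the fundamental group. For polyhedra we also give a necessary and sufficient condition for embeddability which involves only homology.

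As applications, we show that in this range the set of isotopy classes of embeddings of a polyhedron is a homotopy invariant of the target, and that compact subsets of homology spheres embed in Euclidean space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the following question: if a compact space embeds in a closed manifold $N$, does it embed in every closed manifold which is homotopy equivalent to $N$? We will show that, for piecewise linear (PL) manifolds, and so in particular for smooth ones, the answer is yes whenever the codimension is at least three. Our conventions are collected at the end of the Introduction.

The attempt to reduce the existence of embeddings to algebraic topology goes back to van Kampen and Whitney, and we refer to \cite{Skopenkov} for a survey. For a space of dimension $k$ and a target of dimension $d \geq k+3$, the main results are the following.
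\begin{itemize}
\item If the source is a PL \emph{manifold}, then every Poincar\'e embedding is induced by an embedding. This is the theorem of Browder, Casson, Haefliger, Sullivan and Wall \cite[Ch.~11]{Wall}, and it answers our question for submanifolds.
\item In the \emph{metastable range} $2d \geq 3k+3$, the embeddability of a polyhedron is governed by its deleted product. This is due to Weber \cite{Weber} for Euclidean targets and to Harris \cite{Harris} in general, and there is a Euclidean version for compacta by Melikhov and Shchepin \cite{MelikhovShchepin}. Outside this range the criterion is false \cite{SSS}.
\item A sufficiently connected map from a polyhedron can be replaced by an embedding of \emph{another} polyhedron with the same simple homotopy type, by a theorem of Stallings \cite{Stallings}.
\end{itemize}
For a given polyhedron or compactum outside the metastable range, we are not aware of a previous answer. The earlier work closest in spirit to ours is the classification by Cappell and Weinberger of stratified spaces with simply connected links \cite{CappellWeinberger}, see also \cite{Weinberger}. It concerns homeomorphism types of spaces with finitely many manifold strata, and we will not use it.

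Let us explain why the answer is not apparent. Take $N = \mathbb{C}P^n$ with $n \geq 4$, let $K$ be the $(2n-3)$-skeleton of a triangulation of $N$, and let $M$ be a homotopy projective space with a different first Pontryagin class. No neighbourhood of $K$ embeds in $M$ in the expected homotopy class, because the Pontryagin classes would then agree. We will see that $K$ itself does embed. Obstructions built from configuration spaces do not predict this either, since the configuration spaces of a closed manifold are not homotopy invariants of it \cite{LongoniSalvatore}.

\vspace{0.5em}
\noindent\textbf{Embeddings of compacta}

Our main result holds for all \emph{acyclic} maps, that is, for maps which induce isomorphisms on homology with all local coefficients on the target.

\vspace{0.5em}
\noindent\textbf{Theorem \ref{compacta}.} \textit{Let $g \colon N \to M$ be an acyclic map between closed connected PL $d$-manifolds, and let $X \subseteq N$ be a compact subset of dimension at most $d-3$. Then $g|_X$ is homotopic to a topological embedding $X \to M$.}
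\vspace{0.5em}

There is no tameness or local connectivity hypothesis on $X$. The answer to our question is an immediate consequence.

\vspace{0.5em}
\noindent\textbf{Corollary \ref{invariance}.} \textit{Let $X$ be a compact metric space of dimension at most $d-3$.
\begin{enumerate}[label=(\alph*)]
\item If $M$ and $N$ are homotopy equivalent closed connected PL $d$-manifolds, then $X$ embeds in $M$ if and only if it embeds in $N$.
\item If $X$ embeds in a closed PL $d$-manifold with the integral homology of $S^d$, then it embeds in $\R^d$.
\end{enumerate}}

\vspace{0.5em}
\noindent\textbf{Embeddings of polyhedra}

For polyhedra we do not need $N$ to be a manifold, and this leads to a characterization of embeddability. We say that a finite simplicial complex $P$ is a \emph{homology $d$-manifold along} a subcomplex $K$ if the link in $P$ of each simplex $\sigma$ of $K$ has the integral homology of $S^{d-\dim\sigma-1}$. An acyclic map $P \to M$ to a closed $d$-manifold provides $P$ with a fundamental class. We say that it has \emph{degree one along $K$} if this class generates the local homology of $P$ at each point of $K$.

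\vspace{0.5em}
\noindent\textbf{Theorem \ref{criterion}.} \textit{Let $M$ be a closed connected PL $d$-manifold, and $K$ a finite simplicial complex of dimension at most $d-3$. For a map $g_0 \colon K \to M$, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item The map $g_0$ is homotopic to a PL embedding.
\item After subdividing $K$, there is a finite complex $P \supseteq K$ which is a homology $d$-manifold along $K$, and an extension of $g_0$ to an acyclic map $P \to M$ of degree one along $K$.
\end{enumerate}}
\vspace{0.5em}

We stress that $P$ may have any dimension, and that nothing is asked of its local structure away from $K$. A relative form of the argument also deals with uniqueness.

\vspace{0.5em}
\noindent\textbf{Corollary \ref{isotopy}.} \textit{Let $K$ be a compact polyhedron of dimension at most $d-3$. A homotopy equivalence between closed connected PL $d$-manifolds induces a bijection between the sets of ambient isotopy classes of PL embeddings of $K$ in them.}
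\vspace{0.5em}

Let us comment on the proofs. We start from a homotopy equivalence $f \colon M \to P$ and deform it until every point of $K$ has exactly one preimage. The inverse of $f$ over $K$ is then the embedding. Since $f$ is not required to be injective near $K$, Pontryagin classes impose no restriction. We cover $K$ by handles, one for each simplex, and split $f$ along one handle at a time using the classical theorem for a disc. The part of $K$ which leaves a handle poses a problem of the same kind in one dimension less, and we solve it by induction and take the cone. This pattern of induction over strata is familiar from stratified surgery \cite{BrowderQuinn, Weinberger}. The passage from homology spheres to homotopy spheres uses Quillen's plus construction in each link.

For a compactum the extra point is that the construction can be repeated at smaller and smaller scales. Once $f$ is one-to-one over $K$, it matches small dual cells around $K$ with small dual cells in $M$, and the polyhedral theorem can be applied inside each of them. We combine this with \v{S}tan'ko's approximation theorem and with the Baire category argument of Hurewicz from dimension theory.

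We do not treat topological manifolds without a PL structure, nor the case of codimension two. In codimension one the results are false, see Remark \ref{sharpness}.

\subsection*{Notation}
\leavevmode
\begin{itemize}
\item We use the standard results of PL topology as presented in \cite{RS}.
\item We write $\Lk(\sigma,P)$ for the link of a simplex $\sigma$ in $P$, and $D(\sigma)$ for its dual cell in a first derived subdivision. Simplices are non-empty.
\item For a compact polyhedron $L$, we write $\mathring{c}L$ for the open cone on $L$, with height function taking values in $[0,\infty)$, and $cL$ for the part of height at most $1$. The cone on the empty set is a point.
\item The fundamental class $[W]$ of a compact connected manifold has coefficients in the orientation system, which we omit from the notation.
\item A map is \emph{one-to-one over} a subset of its target if every point of that subset has exactly one preimage.
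\item An \emph{$\varepsilon$-map} is a map whose point preimages all have diameter less than $\varepsilon$. The dimension of a compactum is its covering dimension.
\end{itemize}

\section{Splitting homotopy equivalences along handles}

In this section we introduce the class of targets over which our induction will run. We then show that a homotopy equivalence from a manifold to such a target can be split along a single handle. This is the only place where surgery theory enters.

\subsection{Triples and their handles}

\begin{definition}
A \emph{triple} $(P,\partial P,K)$ consists of a compact polyhedron $P$ and two compact subpolyhedra $\partial P$ and $K$. We write $\partial K = K \cap \partial P$.
\begin{enumerate}[label=(\alph*)]
\item The triple is \emph{collared} if $(\partial P,\partial K)$ has a PL collar in $(P,K)$.
\item It is an \emph{$n$-triple} if $\dim K \leq n-3$ and, in some triangulation of the triple, $\Lk(\sigma,P)$ is homotopy equivalent to $S^{n-\dim\sigma-1}$ for every simplex $\sigma$ of $K$ which is not contained in $\partial P$.
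\end{enumerate}
\end{definition}

The condition in (b) does not depend on the triangulation. Indeed, the links in a subdivision are iterated suspensions of the original links, and each original link reappears as the link of a simplex of the same dimension. A compact PL $n$-manifold, its boundary and any subpolyhedron of dimension at most $n-3$ form an $n$-triple.

\begin{definition}
A \emph{handle} of index $k$ in a triple is a PL homeomorphism from $D^k \times \mathring{c}L$ onto an open subset of $P$, under which $\partial P$ corresponds to $\partial D^k \times \mathring{c}L$, and $K$ corresponds to $D^k \times \mathring{c}L_0$ for some subpolyhedron $L_0 \subseteq L$. We write
$$ H = D^k \times cL, \qquad D = D^k \times \{\text{cone point}\}, \qquad F = D^k \times L, $$
and we set $\partial F = \partial D^k \times L$ and $\partial H = (\partial D^k \times cL) \cup F$. A handle determines two new triples:
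\begin{itemize}
\item Its \emph{belt} is the collared triple $(F,\partial F, K \cap F)$.
\item Its \emph{exterior} is $(P_1,\partial P_1,K_1)$, where $P_1$ is the closure of $P \setminus H$, $\partial P_1 = (\partial P \cap P_1) \cup F$, and $K_1 = K \cap P_1$.
\end{itemize}
A triple has a \emph{handle decomposition} of length $0$ if $K$ is empty. It has one of length $\ell$ if it contains a handle whose exterior has a handle decomposition of length $\ell-1$.
\end{definition}

By rescaling the cone we can make a handle as thin as we like. This does not change the PL homeomorphism type of its belt or of its exterior.

\begin{lemma}\label{decomposition}
Every collared triple has a handle decomposition.
\end{lemma}

\begin{proof}
This is the usual construction of handles from a triangulation \cite[Ch.~6]{RS}, which does not use that the links are spheres. Triangulate the triple and pass to the second derived subdivision. The simplicial neighbourhood of $\partial P$ is a collar of the pair $(\partial P,\partial K)$, by uniqueness of regular neighbourhoods, so deleting it does not change the triple up to PL homeomorphism.

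Now list the simplices $\sigma$ of $K$ not contained in $\partial P$ in order of non-decreasing dimension, and delete the stars of their barycentres one at a time. When its turn comes, the star associated to $\sigma$ is a handle of index $\dim\sigma$ in what remains, with $(L,L_0) = (\Lk(\sigma,P),\Lk(\sigma,K))$. At the end nothing is left of $K$.
\end{proof}

\begin{lemma}\label{links}
Consider a handle of index $k$ in an $n$-triple, and set $c=n-k$. Then the following hold:
\begin{enumerate}[label=(\alph*)]
\item We have $c \geq 3$ and $L \simeq S^{c-1}$.
\item The exterior is an $n$-triple, and the belt is an $(n-1)$-triple with $F$ simply connected.
\item The inclusion $P_1 \to P$ is $2$-connected.
\end{enumerate}
In particular, in a collared $n$-triple every map $S^1 \to P$ or $S^2 \to P$ is homotopic to one which misses $K$.
\end{lemma}

\begin{proof}
We have $k \leq \dim K \leq n-3$, and $L$ is the link of a $k$-simplex in the interior of $D$, which gives (a). The assertion about the exterior is clear. As $(F,K \cap F)$ is bicollared in $(P,K)$, we have $\dim (K\cap F) \leq n-4$, and the link in $F$ of a $j$-simplex of $K \cap F$ not in $\partial F$ is the link in $P$ of a $(j+1)$-simplex of $K$. This gives (b). By (a), the space $P$ is obtained from $P_1$ by attaching a $c$-cell, up to homotopy, which gives (c). The last assertion follows by applying (c) along a handle decomposition.
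\end{proof}

\subsection{Admissible maps}

In an $n$-triple, the group $H_n(P,P\setminus x)$ is infinite cyclic for every $x \in K \setminus \partial P$, so the following definition makes sense.

\begin{definition}\label{admissible}
Let $(P,\partial P,K)$ be an $n$-triple and $W$ a compact connected PL $n$-manifold. A PL map $f \colon (W,\partial W) \to (P,\partial P)$ is \emph{admissible} if it satisfies the following conditions:
\begin{enumerate}[label=(\roman*)]
\item The map $W \to P$ is a homotopy equivalence.
\item It has \emph{degree one} at each $x \in K \setminus \partial P$, meaning that the image of $[W]$ generates $H_n(P,P\setminus x)$.
\item The restriction $\partial f \colon \partial W \to \partial P$ is one-to-one over $\partial K$.
\end{enumerate}
\end{definition}

In (ii) the orientation system of $W$ is transported to $P$ using (i). All three conditions are preserved by homotopies relative to $\partial W$. We do not ask that $\partial f$ be a homotopy equivalence.

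\begin{notation}
For the rest of this section we fix an admissible map $f$ and a handle of index $k$, and we write
$$ c = n-k, \qquad A = (\partial f)^{-1}(H), \qquad B = (\partial f)^{-1}(P_1). $$
By (iii), the preimage of $\partial D$ under $\partial f$ is a PL $(k-1)$-sphere, which is empty if $k=0$. It is the zero set of the composite of $\partial f$ with the height function of the cone, which is a PL function. We may therefore choose the handle so thin that $A$ is a regular neighbourhood of this sphere in $\partial W$, with
$$ \partial A = A \cap B = (\partial f)^{-1}(\partial F). $$
\end{notation}

\begin{lemma}\label{boundary}
The image of $[W]$ in $H_n(P,\partial P \cup P_1) \cong H_n(H,\partial H)$ is a generator, and $f$ restricts to a homotopy equivalence of pairs $(A,\partial A) \to (\partial D^k \times cL,\partial F)$.
\end{lemma}

\begin{proof}
The first assertion is condition (ii) at an interior point of $D$. By Lemma \ref{links}, the triad $(H;\partial D^k \times cL,F)$ is homotopy equivalent to the manifold triad
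$$ (D^k \times D^c;\ \partial D^k \times D^c,\ D^k \times S^{c-1}). $$
By naturality of the connecting homomorphisms, $f$ sends the fundamental class of $(A,\partial A)$ to that of $(\partial D^k \times cL,\partial F)$. As $c \geq 3$, both pairs are equivalent to the disc and sphere fibrations of a fibration over $S^{k-1}$ with fibre $S^{c-1}$. The map $f$ is a homeomorphism on the bases, so by the Thom isomorphism it has degree $\pm 1$ on the fibres.
\end{proof}

\subsection{The splitting theorem}

\begin{definition}
The map $f$ is \emph{split} along the handle if there is a regular neighbourhood $H'$ of a properly embedded PL $k$-disc in $W$ such that
$$ H' \cap \partial W = A, \qquad f(H') \subseteq H, \qquad f(W_1) \subseteq P_1, $$
where $W_1$ is the closure of $W \setminus H'$. In this case we write $F' = H' \cap W_1$.
\end{definition}

By Zeeman's unknotting theorem \cite[Ch.~7]{RS}, the pair $(H',F')$ is PL homeomorphic to $(D^k \times D^c,D^k \times S^{c-1})$. Moreover $W_1$ is a compact connected PL manifold with boundary $B \cup F'$.

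\begin{proposition}\label{splitting}
Suppose that $n \geq 5$ or that $P$ is simply connected. Then $f$ is homotopic relative to $\partial W$ to a PL map which is split along the handle.
\end{proposition}

For $n \geq 5$ this will follow from the relative form of the Browder--Casson--Haefliger--Sullivan--Wall theorem \cite[Thm.~11.3 and Cor.~11.3.1]{Wall}. We only need it for the embedding of a disc, where it reads as follows.

\begin{theorem}\label{BCHSW}
Let $W$ be a compact connected PL manifold of dimension $n \geq 5$, and let $c=n-k \geq 3$. Let $A \subseteq \partial W$ be a regular neighbourhood of a PL $(k-1)$-sphere, with closed complement $B$. Let $P = H \cup P_1$ be a union of compact polyhedra, such that $F = H \cap P_1$ satisfies $(H,F) \simeq (D^c,S^{c-1})$. Let $f \colon W \to P$ be a homotopy equivalence with $f(A) \subseteq H$ and $f(B) \subseteq P_1$, and assume that these data form a relative Poincar\'e embedding of $D^k$, that is:
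\begin{enumerate}[label=(\alph*)]
\item The map $f$ induces equivalences from the homotopy fibres of $\partial A \to A$ to those of $F \to H$.
\item The pairs $(H, A \cup_{\partial A} F)$ and $(P_1, B \cup_{\partial A} F)$, formed with mapping cylinders, are Poincar\'e pairs for the classes induced by $[W]$.
\end{enumerate}
Then $f$ is homotopic relative to $\partial W$ to a split map.
\end{theorem}

\begin{remark}
In \cite{Wall} homotopy equivalences are taken to be simple. This is no restriction here. Since $\pi_1(P_1) \to \pi_1(P)$ is an isomorphism, the torsion of $f$ can be cancelled by enlarging $P_1$ to a finite complex which deformation retracts onto it, and a splitting for the enlarged complex gives one for $P_1$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{splitting}]
It suffices to find a continuous split map, as it can then be made PL by relative simplicial approximation. We treat two cases.

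\vspace{0.5em}
\noindent\underline{\textit{The case $n \geq 5$}}: we check the hypotheses of Theorem \ref{BCHSW}. Condition (a) and the first half of (b) are given by Lemma \ref{boundary}. The space $B \cup_{\partial A} F$ is a union of two Poincar\'e pairs along their boundaries, so it is a Poincar\'e complex. Poincar\'e duality holds for $(P,\partial W) \simeq (W,\partial W)$ and for the handle, so by the five lemma it holds for $(P_1,B \cup_{\partial A} F)$ with coefficients in any local system on $P$. Every local system on $P_1$ comes from $P$, by Lemma \ref{links}(c), so (b) holds.

\vspace{0.5em}
\noindent\underline{\textit{The case $n \leq 4$ with $P$ simply connected}}: here either $k=0$, or $k=1$ and $c=3$. The existence of a splitting depends only on the homotopy type of the triad $(P;H,P_1)$. It is also unaffected by a homotopy of $\partial f$ through maps of triads $(\partial W;A,B) \to (P;H,P_1)$, since such a homotopy can be absorbed in a collar. We may therefore assume that the open handle is
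$$ U = D^k \times \R^c, $$
with $H = D^k \times D^c$. By Lemma \ref{boundary} we may also assume that $f$ maps $A$ homeomorphically onto $\partial D^k \times D^c$.

Let $u \colon f^{-1}(U) \to \R^c$ be the second coordinate of $f$. After a small homotopy $u$ is transverse to $0$, and $Z = f^{-1}(D)$ is a compact $k$-manifold. If $k=0$, it is a finite set of signed points with total sign $\pm 1$. If $k=1$, it consists of one arc and some circles. We now show how to reduce the number of components of $Z$ when there is more than one.

Choose two interior points in different components of $Z$, near which $u$ is transverse to $0$, and with opposite signs if $k=0$. Join them by an arc whose interior misses $Z$ and $\partial W$. The space $P \setminus D \simeq P_1$ is simply connected and $U \setminus D$ is connected. Hence, by a homotopy which does not change $Z$, we can arrange that $f$ maps the arc into $U$. A small regular neighbourhood $Q$ of the arc is then a ball with $f(Q) \subseteq U$. As $U$ is convex, we may replace $u|_Q$ by any map with the same values on $\partial Q$.
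\begin{itemize}
\item If $k=0$, the map $u \colon \partial Q \to \R^c \setminus 0$ has degree zero, so it has an extension with no zeros.
\item If $k=1$, then $Z \cap Q$ consists of two arcs. Each joins a zero of $u|_{\partial Q}$ of local degree $+1$ to a zero of local degree $-1$. Let $\theta$ be an orientation preserving PL homeomorphism of $Q$ which fixes the two negative zeros and exchanges the two positive ones. The space $\partial Q \setminus Z$ is homotopy equivalent to a wedge of $2$-spheres, and the maps
$$ u,\ u\theta \colon \partial Q \setminus Z \longrightarrow \R^3 \setminus 0 $$
agree on $H_2$, so they are homotopic. We rescale the homotopy so that its norm interpolates linearly between $|u|$ and $|u\theta|$. It then extends by zero to all of $\partial Q$. Use this homotopy on a collar of $\partial Q$, and use $u\theta$ on the remaining ball. The new zero set in $Q$ consists of two PL arcs which pair the four points in the other way, so the two components of $Z$ have been merged.
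\end{itemize}
Outside $Q$ nothing has changed, so each remaining component still has points where $u$ is transverse, and we can repeat the construction.

In the end $Z$ is a point or a proper PL arc. Since $f(Z \cup A) \subseteq U$, there is a regular neighbourhood $H'$ of $Z$ with $H' \cap \partial W = A$ and $f(H') \subseteq U$. Then $f$ is a map of triads $(W;H',W_1) \to (P;U,P \setminus D)$. The inclusions $H \to U$, $P_1 \to P \setminus D$ and $F \to U \setminus D$ are homotopy equivalences, so $f$ can be deformed into $(P;H,P_1)$ relative to $\partial W$, as required.
\end{proof}

\begin{lemma}\label{pieces}
If $f$ is split, then its restrictions
$$ (F',\partial F') \longrightarrow (F,\partial F) \qquad \text{and} \qquad (W_1,\partial W_1) \longrightarrow (P_1,\partial P_1) $$
satisfy conditions (i) and (ii) of Definition \ref{admissible}, for the belt and the exterior respectively. The first one also satisfies (iii).
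\end{lemma}

\begin{proof}
The connecting homomorphism $H_n(H,\partial H) \to H_{n-1}(F,\partial F)$ is an isomorphism. By Lemma \ref{boundary}, the map $(F',\partial F') \to (F,\partial F)$ is therefore a degree one map of Poincar\'e pairs, and so it is surjective on homology. Both $F'$ and $F$ have the homotopy type of $S^{c-1}$, so $F' \to F$ is a homotopy equivalence.

The spaces $W_1$, $W$, $P_1$ and $P$ all have the same fundamental group $\pi$. By excision and the previous paragraph, $H_*(W,W_1;\Z\pi) \to H_*(P,P_1;\Z\pi)$ is an isomorphism. The five lemma and Whitehead's theorem show that $W_1 \to P_1$ is a homotopy equivalence. This proves (i).

For the exterior, condition (ii) follows by excision. If $x$ is a point of $K \cap F$ outside $\partial F$, then the Mayer--Vietoris homomorphism
$$ H_n(P,P\setminus x) \longrightarrow H_{n-1}(F,F\setminus x) $$
is an isomorphism because $F$ is bicollared. It sends the image of $[W]$ to that of $\pm[F']$, which gives (ii) for the belt. Finally, (iii) holds for the belt because $\partial F' = \partial A = (\partial f)^{-1}(\partial F)$.
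\end{proof}

\section{Embeddings of polyhedra}

We now assemble the splittings of the previous section into our main technical result, Theorem \ref{technical}. In Section 3.2 we deduce the homological criterion from it, and in Section 3.3 we apply it to isotopy classes.

\subsection{Making a map one-to-one over a subpolyhedron}

\begin{theorem}\label{technical}
Let $(P,\partial P,K)$ be a collared $n$-triple and $f \colon (W,\partial W) \to (P,\partial P)$ an admissible map. Suppose that $n \geq 5$ or that $P$ is simply connected. Then $f$ is homotopic relative to $\partial W$ to a PL map which is one-to-one over $K$.
\end{theorem}

\begin{proof}
We prove the statement for all $n$-triples with a handle decomposition, which is enough by Lemma \ref{decomposition}. We use induction on $n$ and, for fixed $n$, on the length of the decomposition. There is nothing to prove if $K$ is empty, and this covers $n \leq 2$.

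By Proposition \ref{splitting} we may assume that $f$ is split along the first handle. We modify it in three steps.

\vspace{0.5em}
\noindent\underline{\textit{The belt}}: by Lemmas \ref{links} and \ref{pieces}, the map $F' \to F$ is admissible for a collared $(n-1)$-triple, and $F$ is simply connected. By induction on $n$, it is homotopic relative to $\partial F'$ to a PL map which is one-to-one over $K \cap F$. Extend this homotopy to a homotopy of $H' \to H$ relative to $A$, and to one of $W_1 \to P_1$ relative to $B$, both ending in PL maps.

At this point the two maps
$$ \partial H' = A \cup F' \longrightarrow \partial H \qquad \text{and} \qquad \partial W_1 = B \cup F' \longrightarrow \partial P_1 $$
are one-to-one over $K \cap \partial H$ and $K \cap \partial P_1$, respectively. Indeed, a point of $\partial K$ has exactly one preimage in $\partial W$, and a point of $K \cap F$ has exactly one in $F'$. For a point which lies in both sets, the former preimage belongs to $\partial F'$, so the two agree.

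\vspace{0.5em}
\noindent\underline{\textit{The handle}}: the pair $(H,K \cap H) = D^k \times (cL,cL_0)$ is the cone on $(\partial H,K \cap \partial H)$, with vertex the centre of $D$. The ball $H'$ is the cone on $\partial H'$. We replace $f|_{H'}$ by the cone on $f|_{\partial H'}$, which is one-to-one over $K \cap H$. As $H$ is contractible, this changes $f$ by a homotopy relative to $\partial H'$.

\vspace{0.5em}
\noindent\underline{\textit{The exterior}}: the map $W_1 \to P_1$ is now admissible. We have $\pi_1(P_1) \cong \pi_1(P)$, and the exterior has a shorter handle decomposition. By induction, this map is homotopic relative to $\partial W_1$ to a PL map which is one-to-one over $K_1$.

\vspace{0.5em}
The maps on $H'$ and $W_1$ glue to a PL map $W \to P$. A point of $K \cap F$ has exactly one preimage in each of $H'$ and $W_1$, and in both cases it is the preimage in $F'$. Any other point of $K$ lies in only one of $H$ and $P_1$. Hence the glued map is one-to-one over $K$.
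\end{proof}

\subsection{The homological criterion}

Let $g \colon P \to M$ be an acyclic map from a finite complex to a closed connected $d$-manifold. Recall that $\pi_1(g)$ is surjective with perfect kernel, and that $g$ is the plus construction with respect to this kernel \cite{HausmannHusemoller}. The \emph{fundamental class} of $P$ is the class which $g$ sends to $[M]$. If $P$ is itself a closed $d$-manifold, then $g$ preserves the orientation systems, because otherwise $P$ would have no homology in degree $d$ with these coefficients. In that case the fundamental class is the usual one, and it generates the local homology at every point.

\begin{theorem}\label{criterion}
Let $M$ be a closed connected PL $d$-manifold, and $K$ a finite simplicial complex of dimension at most $d-3$. For a map $g_0 \colon K \to M$, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item The map $g_0$ is homotopic to a PL embedding.
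\item After subdividing $K$, there is a finite complex $P \supseteq K$ which is a homology $d$-manifold along $K$, and an extension of $g_0$ to an acyclic map $g \colon P \to M$ of degree one along $K$.
\end{enumerate}
\end{theorem}

To apply Theorem \ref{technical} we first have to remove the perfect groups which occur in the links and in the kernel of $\pi_1(g)$.

\begin{lemma}\label{plus}
Let $K \subseteq P$ and $g$ be as in (b). Then there is a compact polyhedron $P^+ \supseteq P$ such that $(P^+,\emptyset,K)$ is a $d$-triple, and $g$ extends to a homotopy equivalence $P^+ \to M$ of degree one along $K$. If $P$ is a PL manifold, we can arrange that $P^+$ agrees with $P$ in a neighbourhood of $K$.
\end{lemma}

\begin{proof}
After a barycentric subdivision, $K$ is a full subcomplex. We modify the links of its simplices in order of decreasing dimension. Let $\sigma$ be a simplex of $K$, and assume that the links of all simplices of $K$ of larger dimension are homotopy spheres. Set
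$$ L = \Lk(\sigma,P), \qquad L_0 = \Lk(\sigma,K), \qquad m = d-\dim\sigma-1 \geq 2. $$
Then $(L,\emptyset,L_0)$ is an $m$-triple. Since $L$ has the homology of $S^m$, it is connected and its fundamental group is perfect.

The plus construction attaches finitely many $2$-cells and then finitely many $3$-cells to $L$, and produces a homology equivalence $L \to L^+$ with $L^+ \simeq S^m$. By Lemma \ref{links}, applied before each of the two rounds of attachments, all attaching maps can be chosen to miss $L_0$. As $L_0$ is full, they can be taken to be simplicial maps into the subcomplex spanned by the vertices outside $K$. We attach the cells as simplicial mapping cones, so that $L$ is a full subcomplex of $L^+$ and no new simplex has a vertex in $K$. Now replace $P$ by
$$ P \cup_{\sigma * L} (\sigma * L^+). $$
This does not change the homotopy type of $P$, as both joins are contractible, and $K$ remains full.

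The only simplices of $K$ whose links have changed are the faces of $\sigma$. The link of $\sigma$ has become $L^+$. If $\sigma = \rho * \tau$ with $\rho$ and $\tau$ non-empty, then the link of $\rho$ has been enlarged by gluing $\tau * L^+$ along $\tau * L$, which does not change its homotopy type. In particular the local homology at the points of $K$ is unchanged, and $g$ extends to an acyclic map of degree one along $K$.

After treating all the simplices, $(P,\emptyset,K)$ is a $d$-triple. If $P$ is a PL manifold this was already the case, and we skip the steps above. Finally, the kernel of $\pi_1(g)$ is perfect, and it is finitely normally generated because $\pi_1(M)$ is finitely presented. We perform the plus construction for this kernel with finitely many cells, whose PL attaching maps miss $K$ by Lemma \ref{links}. This changes nothing near $K$, and $g$ extends to a homotopy equivalence on the result.
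\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
If (a) holds, take for $P$ a triangulation of $M$ which has the image of the embedding as a subcomplex. By the homotopy extension property, $g_0$ extends to a map homotopic to the identity of $M$.

Suppose that (b) holds. If $d \leq 4$, then $2\dim K+1 \leq d$ and (a) holds by general position. If $d \geq 5$, let $g \colon P^+ \to M$ be given by Lemma \ref{plus}, and let $f \colon M \to P^+$ be a PL homotopy inverse. It is admissible for $(P^+,\emptyset,K)$, so by Theorem \ref{technical} we may assume that it is one-to-one over $K$. Then $f$ restricts to a PL homeomorphism $f^{-1}(K) \to K$. Its inverse $e \colon K \to M$ is a PL embedding, and $e \simeq gfe = g_0$.
\end{proof}

\begin{example}
Let $P$ be a finite complex with the homology of $S^d$ which is a homology $d$-manifold along all of its simplices. Collapsing the complement of an open $d$-simplex gives an acyclic map $P \to S^d$ of degree one everywhere. Hence the $(d-3)$-skeleton of $P$ admits a PL embedding in $S^d$. This special case can also be obtained from the double suspension theorem \cite{Cannon} and PL approximation in codimension three \cite{Bryant}, by passing to a link. That argument is particular to polyhedra in spheres.
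\end{example}

\subsection{An application to isotopy classes}

We will use the theorem of Hudson \cite{Hudson} that concordance implies isotopy, in the following form. Let $K$ be a compact polyhedron of dimension at most $d-3$, let $M$ be a closed PL $d$-manifold, and let $G \colon K \times I \to M \times I$ be a PL embedding with $G^{-1}(M \times i) = K \times i$ for $i=0,1$. Then the two ends of $G$ are ambient isotopic.

\begin{corollary}\label{isotopy}
Let $K$ be a compact polyhedron of dimension at most $d-3$. A homotopy equivalence $f \colon M \to N$ between closed connected PL $d$-manifolds induces a bijection between the sets of ambient isotopy classes of PL embeddings of $K$ in $N$ and in $M$.
\end{corollary}

\begin{proof}
If $d \leq 4$, then $2\dim K+2 \leq d$, and by general position both sets are just sets of homotopy classes. Assume that $d \geq 5$. Given a PL embedding $j \colon K \to N$, Theorem \ref{technical} provides a PL map $f_0 \simeq f$ which is one-to-one over $j(K)$, and we set $f^*j = f_0^{-1}j$.

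Let $f_1$ be another choice. A PL homotopy from $f_0$ to $f_1$ gives a map $M \times I \to N \times I$ which is admissible for the collared triple $(N \times I, N \times \partial I, j(K) \times I)$. By Theorem \ref{technical} it can be made one-to-one over $j(K) \times I$ without changing its ends. Its inverse over $j(K) \times I$ is a concordance from $f_0^{-1}j$ to $f_1^{-1}j$, so these embeddings are ambient isotopic. An ambient isotopy of $j$ can be composed with $f_0$. Thus $f^*$ is well defined on isotopy classes, and depends only on the homotopy class of $f$.

If $f_0$ is one-to-one over $j(K)$, and $g_0$ is one-to-one over $f_0^{-1}j(K)$, then $f_0g_0$ is one-to-one over $j(K)$. Hence $(fg)^* = g^*f^*$, and clearly $\mathrm{id}^* = \mathrm{id}$. It follows that a homotopy inverse of $f$ induces an inverse of $f^*$.
\end{proof}

\section{Embeddings of compacta}

In this final section we prove the main theorem. We first approximate an embedded compactum by polyhedra which are in good position with respect to a given triangulation. We then apply Theorem \ref{technical} inside dual cells, in order to pass from one approximation to a finer one with only a small change in $M$.

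\begin{theorem}\label{compacta}
Let $g \colon N \to M$ be an acyclic map between closed connected PL $d$-manifolds, and let $X \subseteq N$ be a compact subset of dimension at most $d-3$. Then $g|_X$ is homotopic to a topological embedding $X \to M$.
\end{theorem}

If $d \leq 4$, then $2\dim X+1 \leq d$, and every map $X \to M$ can be approximated by embeddings by classical dimension theory. We therefore assume from now on that $d \geq 5$, and we fix a compact metric space $X$ of dimension at most $d-3$.

\subsection{Approximation by dual cells}

We need the following consequence of \v{S}tan'ko's approximation theorem \cite{Stanko}, see also \cite{Edwards} and \cite[Ch.~3 and 5]{DavermanVenema}.

\begin{theorem}\label{stanko}
Let $V$ be a PL manifold of dimension $d \geq 5$ without boundary, and $R \subseteq V$ a closed subpolyhedron of dimension at most $2$. Every embedding $X \to V$ is a uniform limit of embeddings whose images are disjoint from $R$.
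\end{theorem}

\begin{lemma}\label{skeleton}
Let $P$ be a compact polyhedron with a metric and a triangulation $T$, and let $V \subseteq P$ be an open subset which is a PL $d$-manifold without boundary. Given an embedding $x \colon X \to V$ and $\varepsilon,\delta>0$, there are a compact polyhedron $K \subseteq V$ of dimension at most $d-3$ and a map $\psi \colon X \to K$ such that:
\begin{enumerate}[label=(\alph*)]
\item The map $\psi$ is an $\varepsilon$-map, it is $\delta$-close to $x$, and it is a uniform limit of embeddings $X \to V$.
\item The polyhedron $K$ lies in the $\delta$-neighbourhood of $x(X)$.
\item If $Q$ is a subcomplex of $T$ which is a PL $q$-manifold, then $(Q,\partial Q,K \cap Q)$ is a collared $q$-triple.
\end{enumerate}
\end{lemma}

\begin{proof}
Decreasing $\delta$, we may assume that the $\delta$-neighbourhood of $x(X)$ lies in $V$, and that every map which is $\delta$-close to $x$ is an $\varepsilon$-map. Let $T_1$ be a subdivision of $T$ with mesh less than $\delta/4$, and let $R$ be its $2$-skeleton. By Theorem \ref{stanko} there is an embedding $x'$ which is $\delta/4$-close to $x$ and misses $R$.

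Let $Y$ be the union of the dual cells $D(\beta)$ of the simplices $\beta$ of $T_1$ with $\dim\beta \geq 3$. Each simplex of the derived subdivision of $T_1$ is the join of its intersections with $R$ and with $Y$. Sliding along the join lines gives maps $r_t \colon P \setminus R \to P \setminus R$ which preserve the simplices of $T_1$, such that $r_t$ is injective for $0 \leq t<1$ and $r_1$ is a retraction onto $Y$. Set $\psi = r_1x'$, and let $K$ be the union of those cells $D(\beta)$ with $\dim\beta\geq 3$ which meet $\psi(X)$. Then (a) and (b) hold, and $\dim K \leq d-3$.

For (c), note that $D(\beta) \cap Q$ is empty unless $\beta \subseteq Q$, in which case it is the dual cell of $\beta$ in $Q$. Hence $\dim(K \cap Q) \leq q-3$. Next, dual cells are transverse to subcomplexes \cite{Cohen}. More precisely, a point in the interior of a simplex $\alpha$ of $T_1$ has a neighbourhood $O \times \mathring{c}\Lk(\alpha,P)$, with $O$ open in $\alpha$, in which
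\begin{itemize}
\item each subcomplex $S$ containing $\alpha$ corresponds to $O \times \mathring{c}\Lk(\alpha,S)$;
\item each dual cell $D(\beta)$ corresponds to $(O \cap D(\beta)) \times \mathring{c}\Lk(\alpha,P)$.
\end{itemize}
If $\alpha \subseteq \partial Q$, then $\mathring{c}\Lk(\alpha,Q)$ is a half-space with boundary $\mathring{c}\Lk(\alpha,\partial Q)$. Thus $(\partial Q,K \cap \partial Q)$ is locally collared in $(Q,K \cap Q)$, and it is collared by the collaring theorem for pairs \cite[Ch.~4]{RS}.
\end{proof}

\subsection{Refining an approximation}

\begin{notation}\label{setting}
In this subsection we fix a compact polyhedron $P$, an open subset $V \subseteq P$ which is a PL $d$-manifold without boundary, and a closed connected PL $d$-manifold $M$. We also fix a homotopy class of homotopy equivalences $M \to P$ which have degree one at every point of $V$, and metrics on $P$ and $M$.
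\end{notation}

\begin{definition}
A \emph{stage} $(f,K,\psi)$ is given by the following data:
\begin{itemize}
\item A compact polyhedron $K \subseteq V$ of dimension at most $d-3$.
\item A PL map $f \colon M \to P$ in the fixed homotopy class, which is one-to-one over $K$.
\item A map $\psi \colon X \to K$ which is a uniform limit of embeddings $X \to V$.
\end{itemize}
The \emph{realization} of the stage is the map $f^{-1}\psi \colon X \to M$.
\end{definition}

\begin{proposition}\label{refine}
Let $\varphi$ be the realization of a stage, and let $\varepsilon,\delta>0$. Then there is a stage whose realization is an $\varepsilon$-map which is $\delta$-close to $\varphi$.
\end{proposition}

\begin{proof}
Let $(f,K,\psi)$ be the given stage. We divide the proof into four steps.

\vspace{0.5em}
\noindent\underline{\textit{Matching the dual cells}}: choose triangulations for which $f$ is simplicial and $K$ is a full subcomplex, and derived subdivisions for which $f$ is still simplicial. Since $M$ is compact and $f$ is one-to-one over $K$, small sets which meet $K$ have small preimages. We can therefore take the triangulation of $P$ so fine that, for each vertex $v$ of $K$, the closed star of $v$ lies in $V$ and $f^{-1}(D(v))$ has diameter less than $\delta/2$.

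For each simplex $\sigma$ of $K$ there is exactly one simplex $\sigma'$ of $M$ with $f(\sigma')=\sigma$, and it is mapped isomorphically. Consequently a simplex of $M$ contains $\sigma'$ if and only if its image contains $\sigma$, and the same holds for proper containment. By the definition of dual cells, this says that
$$ f^{-1}(D(\sigma)) = D(\sigma') \qquad \text{and} \qquad f^{-1}(\partial D(\sigma)) = \partial D(\sigma'). $$
Both cells are PL balls of dimension $d-\dim\sigma \geq 3$. Near the barycentre of $\sigma'$, the map $f$ is the product of the homeomorphism $\sigma' \to \sigma$ with the map $D(\sigma') \to D(\sigma)$. As $f$ has degree one at the barycentre of $\sigma$, the map $\partial D(\sigma') \to \partial D(\sigma)$ has degree $\pm1$.

\vspace{0.5em}
\noindent\underline{\textit{Choosing the new polyhedron}}: the union $O$ of the open cells $D(\sigma) \setminus \partial D(\sigma)$, for $\sigma$ in $K$, is an open neighbourhood of $K$. Apply Lemma \ref{skeleton} to the derived subdivision of $P$ and to an embedding close to $\psi$. We obtain a polyhedron $K_1 \subseteq O$ and an $\varepsilon$-map $\psi_1 \colon X \to K_1$ which is a limit of embeddings, such that
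$$ (D(\sigma),\ \partial D(\sigma),\ K_1 \cap D(\sigma)) $$
is a collared $(d-\dim\sigma)$-triple for each $\sigma$ in $K$. We can also arrange that the distance from $\psi_1$ to $\psi$ is less than the distance between any two disjoint cells $D(v)$ and $D(w)$.

\vspace{0.5em}
\noindent\underline{\textit{Choosing the new map}}: by decreasing induction on the dimension of $\sigma$ in $K$, we construct PL maps $f_\sigma \colon D(\sigma') \to D(\sigma)$, together with homotopies in $D(\sigma)$ from $f$ to $f_\sigma$, such that:
\begin{itemize}
\item The homotopy is constant outside $f^{-1}(O)$.
\item For each simplex $\rho$ of $K$ containing $\sigma$, it restricts on $D(\rho')$ to the homotopy from $f$ to $f_\rho$.
\item The map $f_\sigma$ is one-to-one over $K_1 \cap D(\sigma)$.
\end{itemize}

The sphere $\partial D(\sigma')$ is the union of $D(\sigma') \setminus f^{-1}(O)$ and of the cells $D(\rho')$, where $\rho$ runs over the simplices of $K$ which properly contain $\sigma$. Since $K$ is full, the intersection of two such cells is empty or is again one of them. The first two conditions therefore prescribe a map $\partial D(\sigma') \to \partial D(\sigma)$ and a homotopy to it from $f$. In particular this map has degree $\pm1$.

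We claim that it is one-to-one over $K_1 \cap \partial D(\sigma)$. A point $y$ of this set lies in the open dual cell of a unique simplex $\tau$, and $\tau$ belongs to $K$ because $K_1 \subseteq O$. Any preimage of $y$ lies in a cell $D(\rho')$ with $y \in D(\rho)$. Then $\rho$ is a face of $\tau$, so the unique preimage of $y$ under $f_\rho$ is its preimage under $f_\tau$. This proves the claim.

The cone on this boundary map is thus admissible for the triple associated to $D(\sigma)$. As $D(\sigma)$ is simply connected, Theorem \ref{technical} provides $f_\sigma$. The homotopy extends because $D(\sigma)$ is contractible, and this completes the induction.

The maps $f_\sigma$, together with the restriction of $f$ to $M \setminus f^{-1}(O)$, glue to a PL map $f_1 \simeq f$. The argument used for the claim shows that $f_1$ is one-to-one over $K_1$. Hence $(f_1,K_1,\psi_1)$ is a stage.

\vspace{0.5em}
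\noindent\underline{\textit{The estimate}}: the realization $\varphi_1$ of this stage has the same point preimages as $\psi_1$, so it is an $\varepsilon$-map. Given $p \in X$, choose vertices $v,w$ of $K$ with $\psi(p) \in D(v)$ and $\psi_1(p) \in D(w)$. By the choice of $\psi_1$ these two cells meet, so $v$ and $w$ span a simplex of $K$, and $D(v')$ meets $D(w')$. We have $\varphi(p) \in D(v')$ and $\varphi_1(p) \in D(w')$, and each of these cells has diameter less than $\delta/2$. Therefore $\varphi_1$ is $\delta$-close to $\varphi$.
\end{proof}

\subsection{Homotopy invariance of embeddability}

\begin{proof}[Proof of Theorem \ref{compacta}]
Applying Lemma \ref{skeleton} to the inclusion $X \subseteq N$ gives a polyhedron $K \subseteq N$ of dimension at most $d-3$ and a map $\psi \colon X \to K$, which is a limit of embeddings in $N$ and is homotopic to the inclusion. By Lemma \ref{plus}, the map $g$ extends to a homotopy equivalence $P \to M$, where $P=N^+$ agrees with $N$ on an open neighbourhood $V$ of $K$. Its homotopy inverses have degree one at every point of $V$, so we are in the setting of Notation \ref{setting}. By Theorem \ref{technical} there is a PL homotopy inverse $f$ which is one-to-one over $K$. Then $(f,K,\psi)$ is a stage, and its realization $\varphi$ satisfies
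$$ \varphi \simeq gf\varphi = g\psi \simeq g|_X. $$

Let $\mathcal{S}$ be the closure of the set of realizations of stages in the space of maps $X \to M$, with the uniform metric. It is a complete metric space containing $\varphi$. For each $i \geq 1$, the $(1/i)$-maps form an open subset of $\mathcal{S}$ because $X$ is compact, and this subset is dense by Proposition \ref{refine}. By Baire's theorem the injective maps are dense in $\mathcal{S}$. An injective map which is close enough to $\varphi$ is homotopic to it, and is an embedding since $X$ is compact.
\end{proof}

\begin{corollary}\label{invariance}
Let $X$ be a compact metric space of dimension at most $d-3$.
\begin{enumerate}[label=(\alph*)]
\item If $M$ and $N$ are homotopy equivalent closed connected PL $d$-manifolds, then $X$ embeds in $M$ if and only if it embeds in $N$.
\item If $X$ embeds in a closed PL $d$-manifold with the integral homology of $S^d$, then it embeds in $\R^d$.
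\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Theorem \ref{compacta} to a homotopy equivalence and to its inverse. For (b), a degree one map from a homology sphere to $S^d$ is acyclic, so $X$ embeds in $S^d$. Its image misses a point, since $\dim X<d$.
\end{proof}

\begin{remark}\label{sharpness}
We end with two limitations of these results.
\begin{enumerate}[label=(\roman*)]
\item Some condition on the codimension is needed. By Casler's theorem \cite{Casler}, a standard spine of a $3$-manifold determines its regular neighbourhood. A PL embedding of a standard spine of $L(7,1)$ in $L(7,2)$ would therefore make the first lens space a connected summand of the second. This is impossible, although the two are homotopy equivalent.
\item Corollary \ref{isotopy} cannot be upgraded to an equivalence between spaces of embeddings. This already fails when $K$ consists of two points, for the same pair of lens spaces \cite{LongoniSalvatore}.
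\end{enumerate}
\end{remark}

\end{document}
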